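\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\hR}{\widehat R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Quasianalytic Artin approximation]{Artin approximation for quasianalytic Denjoy--Carleman classes}
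\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of equations $F(x,y)=0$ in which $F$ belongs to a quasianalytic Denjoy--Carleman class $C_M$. We prove that every formal solution can be approximated to any order by solutions in a Denjoy--Carleman class that depends only on $M$ and is still quasianalytic. No growth or regularity condition is imposed on the logarithmically convex sequence $M$. For these classes, the linear case answers a question of Belotto da Silva, Biborski and Bierstone, who treated one equation in one unknown. The proof attaches a complex zero set to a quasianalytic ideal, using optimally truncated almost holomorphic extensions and H\"ormander's $L^2$ estimates. We also determine exactly the Denjoy--Carleman classes in which the solutions can always be found.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=(M_k)_{k\geq0}$ be a \emph{weight}, by which we mean that $M_0=1$ and that the quotients $\mu_k=M_k/M_{k-1}$ satisfy $1\leq\mu_1\leq\mu_2\leq\cdots$ and $\mu_k\to\infty$. A smooth function $f$ on an open subset of $\R^n$ belongs to the \emph{Denjoy--Carleman class} $C_M$ if on each compact set
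\begin{equation}\label{DC}
|D^\alpha f|\leq C^{|\alpha|+1}\alpha!\,M_{|\alpha|}\qquad\text{for all }\alpha,
\end{equation}
with some constant $C$. (Bounded quotients would give the real analytic functions.) By the Denjoy--Carleman theorem, the germs of class $C_M$ are determined by their Taylor series exactly when
\begin{equation}\label{QA}
\sum_{k\geq1}\frac1{k\mu_k}=\infty .
\end{equation}
In that case $M$ and $C_M$ are called \emph{quasianalytic}. Given a smooth germ $F:(\R^n\times\R^m,0)\to\R^l$, a \emph{formal solution} of
\begin{equation}\label{System}
F(x,y)=0
\end{equation}
is a vector $\hat y(x)\in\R[[x]]^m$ with $\hat y(0)=0$ which gives zero when substituted into the Taylor series of $F$. For equations that are polynomial in $y$ the condition $\hat y(0)=0$ can be dropped, by a translation.

Artin \cite{Artin} proved that when $F$ is analytic, every formal solution is approximated to any order by analytic solutions. P\l oski \cite{Ploski} showed that it even lies in an analytic family of solutions, and Tougeron \cite{Tou76} showed that it is the Taylor series of a smooth solution. These theorems rest on Weierstrass division and preparation, which fail in quasianalytic classes \cite{Childress,ABBNZ}. The general theorem of Popescu \cite{Popescu} requires a Noetherian ring. Belotto da Silva and Kiro \cite{BK} recently found a quasianalytic class whose ring of germs in two variables is Noetherian, and another whose rings of germs are not Noetherian in any dimension $n\geq2$. Approximation for linear equations implies Noetherianity. So Artin's theorem is false in general if the solutions are required to stay in $C_M$.

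For an arbitrary quasianalytic class, the closest earlier result is due to Belotto da Silva, Biborski and Bierstone \cite{BBB}. It concerns \emph{one equation in one unknown}, $l=m=1$, in a class $C_M$ closed under differentiation. They prove that a formal solution of a nonzero equation is the Taylor series of a solution which is definable in the o-minimal structure generated by $C_M$, and which lies in the shifted class $C_{M^{(p)}}$, $M^{(p)}_k=M_{pk}$, for some $p$. They ask whether a quasianalytic solution with a controlled loss of regularity also exists for a formally solvable linear equation
\begin{equation}\label{Linear}
f_1(x)y_1+\cdots+f_m(x)y_m=g(x).
\end{equation}
Their method descends from blowings-up and power substitutions. The shift is unavoidable in such a descent \cite{BBK}, and the shifted class is in general not quasianalytic.

In this article we treat arbitrary systems, for every quasianalytic weight, and we find the exact loss of regularity. It turns out to be small enough to preserve \eqref{QA}. For an integer $p\geq1$ put
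\begin{equation}\label{Mp}
\mu_k^{[p]}=\min_{j>pk}\ \max\left\{\mu_j,\ \Big(\frac{\mu_j}{\log (j/pk)}\Big)^{p}\right\},\qquad M_k^{[p]}=\mu_1^{[p]}\cdots\mu_k^{[p]} .
\end{equation}
One has $M_k\leq M_k^{[p]}\leq M_{4pk}$. The main theorem is the following.

\begin{thm}\label{Main}
Let $M$ be a quasianalytic weight. Then all the classes $C_{M^{[p]}}$ are contained in a single quasianalytic Denjoy--Carleman class $C_{M^*}$, and the following holds. Let $F$ be of class $C_M$, with $n,m,l$ arbitrary, and let $\hat y$ be a formal solution of \eqref{System}. Then there exist integers $p$ and $m'$, a germ $Y:(\R^n\times\R^{m'},0)\to(\R^m,0)$ of class $C_{M^{[p]}}$, and $\hat z\in\R[[x]]^{m'}$ with $\hat z(0)=0$, such that
\[
F(x,Y(x,z))\equiv0\qquad\text{and}\qquad \hat y(x)=Y(x,\hat z(x))\quad\text{in }\R[[x]]^m .
\]
In particular, for every $k$ the system \eqref{System} has a solution $y(x)$ of class $C_{M^{[p]}}\subset C_{M^*}$ which agrees with $\hat y$ up to order $k$.
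\end{thm}

The first corollary answers the question of \cite{BBB} for Denjoy--Carleman classes. It also places the solutions found there in a quasianalytic Denjoy--Carleman class.

\begin{cor}\label{Membership}
If $f_1,\dots,f_m,g$ are germs of a quasianalytic class $C_M$ and \eqref{Linear} has a formal solution, then it has a solution of class $C_{M^{[p]}}$ for some $p$. If $l=m=1$ and $F\neq0$ in Theorem \ref{Main}, then $\hat y$ itself is the Taylor series of a solution of class $C_{M^{[p]}}$.
\end{cor}

The next one extends Tougeron's theorem.

\begin{cor}\label{Smooth}
Under the assumptions of Theorem \ref{Main}, $\hat y$ is the Taylor series of a $C^\infty$ solution of \eqref{System}.
\end{cor}

We also obtain the usual geometric consequence of approximation.

\begin{cor}\label{Equivalence}
Let $f,g:(\R^n,0)\to\R^l$ be germs of a quasianalytic class $C_M$. If their Taylor series differ by a formal change of coordinates in $\R^n$, then $g=f\circ\varphi$ for a germ of a diffeomorphism $\varphi$ of class $C_{M^*}$.
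\end{cor}

The loss of regularity in Theorem \ref{Main} cannot be reduced for any $M$.

\begin{thm}\label{Optimal}
Let $M$ be a quasianalytic weight and let $L$ be any weight. The following are equivalent.
\begin{enumerate}
\item[(i)] Every formal solution of every system of class $C_M$ is approximated to any order by solutions of class $C_L$.
\item[(ii)] For every $q\geq1$ and every germ $g$ of class $C_M$ at $0\in\R^2$, the equation $(x_1^{2q}+x_2^2)\,y=g$ has a solution of class $C_L$ whenever it has a formal solution.
\item[(iii)] $\sup_k\big(M^{[p]}_k/L_k\big)^{1/k}<\infty$ for every $p$.
\end{enumerate}
\end{thm}

The main ingredient of Theorem \ref{Main} is that, although $C_M$ need not have Noetherian local rings, it always lies in a quasianalytic class that does. We say that a function is of class $\cQ$ if near each point it belongs to $C_{M^{[p]}}$ for some $p$. We write $\cQ_n$ for the ring of real valued germs of class $\cQ$ at $0\in\R^n$.

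\begin{thm}\label{Hull}
For every quasianalytic weight $M$ and every $n$, the ring $\cQ_n$ is an excellent regular local ring with completion $\R[[x]]$.
\end{thm}

\begin{rmk}
For Denjoy's weight $\mu_k=\log(k+e)$, the choice $j=k^2$ in \eqref{Mp} gives $\mu_k^{[p]}\leq2\mu_k$ for large $k$. So nothing is lost, whereas $C_{M^{(2)}}$ is not quasianalytic. Next let $\mu_k=i!$ on the $i$th of a sequence of consecutive blocks of integers, long enough for \eqref{QA} to hold. At the end $k$ of the $i$th block, $(M^{[2]}_k/M_k)^{1/k}\geq\sqrt{i+1}$, so here a loss does occur. We do not claim that our solutions are definable in the structure generated by $C_M$. Nor do we treat smooth functions definable in a general polynomially bounded structure, which are also considered in \cite{BBB}.
\end{rmk}

Our analytic tool is the scheme used by Xu \cite{Xu} for Bergman kernels of Gevrey potentials. One takes an almost holomorphic extension whose $\dbar$ vanishes at an explicit rate, stops a divergent expansion at its least term, and restores holomorphy by H\"ormander's estimates at the cost of that term. Such extensions go back to Dyn'kin \cite{Dynkin} for general weights, and holomorphic approximation on shrinking domains was applied to a division problem in one variable by Thilliez \cite{Th20}. Here the scheme gives an ideal a complex zero set in each thin tube around $\R^n$. We show that a function which belongs formally to the ideal is very small on that set. The smallness has to be carried only over a distance $t^\alpha$ in a tube of width $t$, and quasianalyticity survives because $t^{\alpha-1}$ is integrable at $0$.

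For further background on quasianalytic geometry we refer to \cite{BM,BM17,RSW} and to the survey \cite{Th08}. Rings of formal series whose coefficients satisfy \eqref{DC} at the origin are studied in \cite{CC,Mouze}, the second of which proves an Artin theorem for them. Those results do not produce functions, since such a series need not come from a function of the class.

\subsection*{Organization of the paper}
Section \ref{SecDivision} states a division theorem for complete intersections and sets up the holomorphic approximations. That theorem is proved in Section \ref{SecEstimates}. In Section \ref{SecNonlinear} we deduce Theorem \ref{Main} and its corollaries from Theorem \ref{Hull}, which is proved in Section \ref{SecFinite}. Section \ref{SecOptimal} is devoted to Theorem \ref{Optimal}. The lemmas of Section \ref{SecDivision} are proved in Section \ref{SecLemmas}.

\section{Division by complete intersections}\label{SecDivision}

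From now on $M$ is a fixed quasianalytic weight. We write $R=\cQ_n\otimes_\R\C$ for the complex valued germs, $\fm$ for those vanishing at $0$, and $\hR=\C[[x]]$. The Taylor map is injective by Lemma \ref{Weights} below, and we regard $R$ as a subring of $\hR$.

Let $1\leq c<n$, let $f=(f_1,\dots,f_c)$ have entries in $\fm$, and let $\ell$ be a linear form. Put
\begin{equation}\label{Data}
J=(f_1,\dots,f_c)R,\qquad \Delta=\ell\cdot\det\Big(\frac{\partial f_i}{\partial x_j}\Big)_{1\leq i,j\leq c}.
\end{equation}
We call $(f,\Delta)$ \emph{admissible} if the ideal $(f_1,\dots,f_c,\Delta)\hR$ has height $c+1$.

\begin{prop}\label{Division}
If $(f,\Delta)$ is admissible, there is an integer $N$ such that $\Delta^N(J\hR\cap R)\subset J$.
\end{prop}

The rest of this section collects the tools for the proof. The proofs of the lemmas are postponed to Section \ref{SecLemmas}.

\subsection{The class $\cQ$}\label{SubClass}
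For $\lambda\geq1$ let
\[
K(\lambda)=\#\{j\geq1:\mu_j\leq\lambda\},\qquad K_p(\lambda)=\frac1p\max_{1\leq j\leq K(\lambda)}\,j\exp\big(-\mu_j\lambda^{-1/p}\big),
\]
with $K_p(\lambda)=0$ if $K(\lambda)=0$. The function $K_p$ is nondecreasing and unbounded, and \eqref{Mp} says that
\begin{equation}\label{Counting}
\mu_k^{[p]}\leq\lambda\iff k\leq K_p(\lambda).
\end{equation}
We denote the least terms by $h(t)=\inf_kM_kt^k$ and $h_p(t)=\inf_kM^{[p]}_kt^k$. For $t\leq1$ the second infimum is attained at $k=\lfloor K_p(1/t)\rfloor$, and
\begin{equation}\label{Integral}
\log\frac1{h_p(t)}=\int_1^{1/t}\lfloor K_p(\lambda)\rfloor\,\frac{d\lambda}\lambda .
\end{equation}

\begin{lemma}\label{Weights}
Each $M^{[p]}$ is a quasianalytic weight. We have
\[
\mu_k\leq\mu_k^{[p]}\leq\mu_k^{[p+1]},\qquad \mu_{2k}^{[p]}\leq\mu_k^{[2p]},\qquad M_k^{[p]}\leq M_{4pk}.
\]
There is a quasianalytic weight $M^*$ such that $C_{M^{[p]}}\subset C_{M^*}$ for all $p$.
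\end{lemma}

Every Denjoy--Carleman class is closed under composition and satisfies the inverse function theorem \cite[Theorems 4.7 and 4.10]{BM}. Differentiation and division by a coordinate replace $M_k^{[p]}$ by $M^{[p]}_{k+1}\leq\mu_1^{[p]}M_k^{[2p]}$, so they preserve $\cQ$. Thus $\cQ$ satisfies the axioms (3.1)--(3.6) of \cite{BM}. In particular $R$ is a local ring, $\fm=(x_1,\dots,x_n)R$, and $R/\fm^k=\hR/\fm^k\hR$.

We shall use resolution of singularities \cite[Theorems 5.9 and 5.12]{BM} in the following form. \emph{Given finitely many nonzero real germs of class $\cQ$ at $0$, there is a proper map of class $\cQ$ from a manifold onto a neighborhood of $0$ such that, in suitable coordinates centered at any point, the pullback of each germ is a monomial times a unit.}

\subsection{Almost holomorphic extensions and holomorphic approximations}
Except in Section \ref{SecOptimal}, the parameters $t,\tau,\rho$ now range over small numbers of the form $2^{-j}$.

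\begin{defn}
A function $\eps(t)\geq0$ is negligible if $\eps(t)\leq h_p(pt)$ for some $p$ and all small $t$. We write $\cN(t)$ for any quantity bounded by a negligible function, uniformly in the other variables.
\end{defn}

The formula \eqref{Mp} was chosen to make part (b) of the next lemma true.

\begin{lemma}\label{Negligible}
{\rm(a)} Negligible functions are $O(t^\infty)$, and a sum of two of them is negligible. If $\eps$ is negligible, so are $\eps(t)^\theta$ for $\theta>0$, $t^{-N}\eps(t)$, $\eps(2t)$ and $\sum_{\tau\leq t}\eps(\tau)$.

{\rm(b)} For any $p\geq1$, $0<\alpha\leq1$ and $C,\tau_0>0$, the following function is negligible:
\[
\eps(t)=\min_{t\leq\tau\leq\tau_0}h_p(p\tau)^{\exp(-C-Ct^\alpha/\tau)}.
\]
\end{lemma}

Let $T(r,b)=\{z\in\C^n:|\Real z|<r,\ |\Imag z|<b\}$. A \emph{family} $U=(U_t)$ consists of holomorphic functions $U_t$ on the tubes $T(r,\kappa t)$, for some $r,\kappa>0$ and all small $t$. In each argument we may decrease $r$, $\kappa$ and the range of $t$ finitely many times without saying so. A family is \emph{moderate} if $\sup|U_t|\leq t^{-N}$ for some $N$, and \emph{negligible} if $U_t=\cN(t)$. By Cauchy's estimates both properties pass to derivatives.

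In the manner of Colombeau \cite{Colombeau}, let $\cA$ be the ring of moderate families modulo negligible ones. The shift $(\sigma U)_t=U_{2t}$ is a ring endomorphism of $\cA$, and
\begin{equation}\label{Surjective}
(1-\sigma)\cA=\cA,
\end{equation}
because $U_t=\sum_{t\leq\tau\leq t_0}W_\tau$ is moderate when $W$ is, and satisfies $U_t-U_{2t}=W_t$.

\begin{lemma}\label{Approximation}
{\rm(a)} Suppose that $U_t-U_{2t}=\cN(t)$ on $T(r,\kappa t)$. Then $U_t$ converges on the real ball $|x|<r$ to a function $g$ of class $\cQ$. For every $r'<r$ and every $\alpha$, the functions $D^\alpha U_t$ are uniformly bounded on $T(r',\kappa t/2)$, and $D^\alpha U_t-D^\alpha g=\cN(t)$ for $|x|<r'$.

{\rm(b)} A bounded family which is $\cN(t)$ at the real points is negligible.

{\rm(c)} Every $g\in R$ is the limit of a family as in {\rm(a)}.
\end{lemma}

The lemma identifies $R$ with the subring of $\cA$ fixed by $\sigma$. We write $(g_t)$ for a family representing $g\in R$.

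Now let $(f,\Delta)$ be admissible. Fix representatives $f_t=(f_{1,t},\dots,f_{c,t})$, and define $\Delta_t$ from them by the formula \eqref{Data}. For $0\leq k\leq c$ let
\[
V_t^k=\{z\in T(r,\kappa t):f_{1,t}(z)=\cdots=f_{k,t}(z)=0\},\qquad V_t=V^c_t .
\]
These sets are complex manifolds where $\Delta_t\neq0$. The map $\Psi_t=(f_t,z_{c+1},\dots,z_n)$ satisfies a quantitative inverse function theorem.

\begin{lemma}\label{Move}
Let $z$ lie in a smaller tube, let $\Delta_t(z)\neq0$, and let $b\in\C^n$ satisfy $|b|\leq t^2|\Delta_t(z)|^2$. Then there is a unique $z'$ with $|z'-z|<t^{3/2}|\Delta_t(z)|$ and $\Psi_t(z')=\Psi_t(z)+b$. It depends holomorphically on $(z,b)$, and
\[
|z'-z|\leq C|b|/|\Delta_t(z)|,\qquad |\Delta_t(z')|\geq|\Delta_t(z)|/2 .
\]
\end{lemma}

The next lemma is proved by the standard interpolation argument, as in \cite{BT}. Part (b) allows us to ignore the set where $\Delta_t$ is negligible.

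\begin{lemma}\label{Extension}
Let $\eta_t\geq0$ be negligible. Let $\varphi_t$ be holomorphic on $V_t^k\cap\{|\Delta_t|>\eta_t\}$ with $|\varphi_t|\leq1$, and put $\varphi_t=0$ on the rest of $V^k_t$.

{\rm(a)} If $\eta_t=0$, there is a moderate family $U$ with $U_t=\Delta_t^{2k+2}\varphi_t$ on $V_t^k\cap\{\Delta_t\neq0\}$.

{\rm(b)} If $\eta_t>0$, there is a moderate family $U$ with $U_t=\Delta_t^{2k+5}\varphi_t+\cN(t)$ on $V_t^k$.
\end{lemma}

Finally we introduce the ideals
\[
Z_k=\{W\in\cA:\ \Delta_tW_t=\cN(t)\text{ on }V_t^k\}\ \supset\ (f_1,\dots,f_k)\cA .
\]

\begin{lemma}\label{OneScale}
{\rm(a)} There is $N$ such that $\Delta^NZ_k\subset(f_1,\dots,f_k)\cA$ for $0\leq k\leq c$.

{\rm(b)} If $1\leq k\leq c$, $W\in\cA$ and $f_kW\in Z_{k-1}$, then $W\in Z_{k-1}$.
\end{lemma}

\section{The estimates on the complex zero set and the proof of Proposition \ref{Division}}\label{SecEstimates}

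Lemma \ref{OneScale} divides in each tube separately. We first make the quotients in different tubes fit together.

\begin{lemma}\label{Descent}
{\rm(a)} If $U\in\cA$ and $(1-\sigma)U\in Z_k$, there is $u\in R$ with $\Delta^NU-u\in(f_1,\dots,f_k)\cA$. Here $N$ is as in Lemma \ref{OneScale}.

{\rm(b)} There is $N'$ such that $\Delta^{N'}(Z_k\cap R)\subset(f_1,\dots,f_k)R$ for $0\leq k\leq c$.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{OneScale}(a) and \eqref{Surjective}, we can write $\Delta^N(1-\sigma)U=\sum_{i\leq k}f_i\,(1-\sigma)W_i$. Then $u=\Delta^NU-\sum f_iW_i$ is fixed by $\sigma$, so it belongs to $R$.

(b) For $k=0$ we have $\Delta Z_0=0$. Let $k\geq1$ and $g\in Z_k\cap R$. Choose $W\in\cA$ with $\Delta^Ng-f_kW\in(f_1,\dots,f_{k-1})\cA$. Applying $1-\sigma$ gives $f_k(1-\sigma)W\in Z_{k-1}$, hence $(1-\sigma)W\in Z_{k-1}$ by Lemma \ref{OneScale}(b). By (a) there is $u\in R$ with $\Delta^NW-u\in Z_{k-1}$. Then $\Delta^{2N}g-f_ku\in Z_{k-1}\cap R$, and we conclude by induction on $k$.
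\end{proof}

So Proposition \ref{Division} follows from the next estimate, which occupies the rest of this section.

\begin{prop}\label{Small}
If $(f,\Delta)$ is admissible and $g\in J\hR\cap R$, then $g_t=\cN(t)$ on $V_t$.
\end{prop}

We begin by reducing to the points where $\Delta_t$ is at least a fixed power of $t$.

\begin{lemma}\label{Maximum}
There is an integer $d\geq2$ such that every $z^0\in V_t$ in a smaller tube satisfies
\[
|g_t(z^0)|\leq\sup\big\{|g_t(z)|:\ z\in V_t,\ |z-z^0|\leq t^2,\ |\Delta_t(z)|\geq t^{d-1}\big\}.
\]
\end{lemma}

\begin{proof}
By admissibility there are linear forms $\ell_{c+2},\dots,\ell_n$ such that the entries of $\Phi=(f,\Delta,\ell_{c+2},\dots,\ell_n)$ generate an ideal of finite colength $\nu\geq1$ in $\hR$. This ideal contains $\fm^\nu$. By Nakayama's lemma it is also generated by the Taylor polynomial $P_0$ of $\Phi$ of degree $\nu$.

Let $P$ range over the polynomial maps $\C^n\to\C^n$ of degree at most $\nu$. The germ of $(z,P)\mapsto(P(z),P)$ at $(0,P_0)$ has a local algebra of dimension $\nu$. By the holomorphic preparation theorem, the local ring of its source is generated by $\nu$ elements as a module over that of its target. Hence there are monic polynomials $\Theta_i(\,\cdot\,;b,P)$ of degree $\nu$, with coefficients holomorphic in $(b,P)$ near $(0,P_0)$, such that
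\[
\Theta_i(z_i;P(z),P)=0\quad\text{for $(z,P)$ near }(0,P_0),\qquad 1\leq i\leq n .
\]

Put $d=2\nu+3$. We may assume $|\Delta_t(z^0)|<t^{d-1}$. Let $\Gamma$ be the connected component of $z^0$ in
\[
\{z\in V_t:\ |z-z^0|<t^2,\ |\Delta_t(z)|<t^{d-1},\ \ell_j(z)=\ell_j(z^0)\text{ for all }j\}.
\]
Take for $P$ the Taylor polynomial of degree $\nu$ of $\Phi_t$ at $z^0$. It is close to $P_0$ when $r$ and $t$ are small. For $|z-z^0|<t^2$ we have $|\Phi_t-P|\leq Ct^{2\nu+2}$, so $|P(z)-P(z^0)|\leq Ct^{2\nu+2}$ on $\Gamma$. Therefore $|\Theta_i(z_i;P(z^0),P)|\leq Ct^{2\nu+2}$ on $\Gamma$, and $z_i$ lies in a union of $\nu$ discs of radius $Ct^{2+2/\nu}$. Since $\Gamma$ is connected, its diameter is less than $t^2/2$. It follows that $|\Delta_t|=t^{d-1}$ on $\overline\Gamma\setminus\Gamma$. The set $\Gamma$ is locally defined by $n-1$ holomorphic equations, so it has no isolated points. The maximum principle gives $|g_t(z^0)|\leq\max_{\overline\Gamma\setminus\Gamma}|g_t|$.
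\end{proof}

We cannot apply resolution of singularities to the sets $V_t$, because they depend on the choice of $f_t$. We apply it to a model built from finitely many derivatives of $f$. For $v\in\C^n$ let
\[
f^*(x,v)=\sum_{|\alpha|\leq2d+1}\frac{D^\alpha f(x)}{\alpha!}\,v^\alpha .
\]
Let $\cW$ be the set of points $(s,x,\xi,a,E)$ near the origin of $\R\times\R^n\times\C^n\times\C^c\times\C^{n\times c}$ such that
\begin{equation}\label{Model}
f^*(x,s\xi)=s^{2d+1}a,\qquad D_vf^*(x,s\xi)\,E=s^dI_c .
\end{equation}
It is the zero set of a nonzero real function of class $\cQ$, namely a sum of squares. We resolve this function together with $s$. Near each point above the origin, the preimage of $\cW$ is a union of coordinate hyperplanes. Restrict the resolution to one of these hyperplanes on which $s$ does not vanish identically. We get a germ of class $\cQ$
\[
\phi:(\R^{n'},0)\to(\cW,0),\qquad \phi(w)=(s(w),x(w),\xi(w),a(w),E(w)),
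\]
where $s(w)$ is a unit times a monomial $w^\beta$, with $\beta\neq0$. We call such a germ a \emph{chart}. Since the resolution is proper and onto, we have the following covering property.
\begin{equation}\label{Cover}
\begin{minipage}{0.85\textwidth}
If a small ball $B_\phi$ centered at $0$ is assigned to each chart $\phi$, then finitely many of the sets $\phi(B_\phi)$ cover all the points of $\cW\cap\{s\neq0\}$ near the origin.
\end{minipage}
\end{equation}

Fix a chart, and choose representatives $s_\tau,x_\tau,\xi_\tau,a_\tau,E_\tau$ of its components. We take $s_\tau(\omega)$ to be $\omega^\beta$ times a representative of the unit. For $r_\phi,\kappa_\phi\in(0,\frac12)$ put
\[
\Omega_\tau=\{\omega\in T(r_\phi,\kappa_\phi\tau)\subset\C^{n'}:\ |\omega^\beta|<\kappa_\phi\tau\}.
\]
The next lemma parametrizes an approximate zero set of $f_\tau$, holomorphically even across $\{\omega^\beta=0\}$. The substitution is the one in Tougeron's implicit function theorem \cite{Tou72}.

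\begin{lemma}\label{Parametrization}
If $r_\phi$ and $\kappa_\phi$ are small, there are holomorphic maps $u_\tau:\Omega_\tau\to\C^c$ with $|u_\tau|\leq1$ such that
\[
\Pi_\tau=x_\tau+s_\tau\xi_\tau+s_\tau^{d+1}E_\tau u_\tau
\]
takes values in $T(r,\kappa\tau)$ and satisfies $f_\tau\circ\Pi_\tau=\cN(\tau)$ and $\Pi_\tau-\Pi_{2\tau}=\cN(\tau)$ on $\Omega_\tau$.
\end{lemma}

\begin{proof}
Since $x(w)$ is real, $|\Imag x_\tau|\leq C\kappa_\phi\tau+\cN(\tau)$ on $T(r_\phi,\kappa_\phi\tau)$. Define $f^*_\tau$ like $f^*$, with $f_\tau$ in place of $f$. By \eqref{Model} and Lemma \ref{Approximation}(b),
\[
f_\tau^*(x_\tau,s_\tau\xi_\tau)=s_\tau^{2d+1}a_\tau+\cN(\tau),\qquad D_vf^*_\tau(x_\tau,s_\tau\xi_\tau)E_\tau=s_\tau^dI_c+\cN(\tau).
\]
For $|u|<2$ let $v=s_\tau(\xi_\tau+s_\tau^dE_\tau u)$. On $\Omega_\tau$ we have $|v|\leq C\kappa_\phi\tau$, so the segment from $x_\tau$ to $x_\tau+v$ lies in $T(r,\kappa\tau)$. Apply Taylor's formula with integral remainder to $f_\tau(x_\tau+v)$, and then expand the polynomial $f_\tau^*(x_\tau,\cdot)$ at $s_\tau\xi_\tau$. This gives
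\[
f_\tau(x_\tau+v)=s_\tau^{2d+1}\big(a_\tau+u+s_\tau S_\tau(\omega,u)\big)+\cN(\tau).
\]
Here $S_\tau$ is a fixed polynomial in $s_\tau,\xi_\tau,E_\tau,u$, the derivatives of $f_\tau$ at $x_\tau$, and weighted averages of the derivatives of order $2d+2$ over the segment. So $S_\tau$ is holomorphic and uniformly bounded, and $S_\tau-S_{2\tau}=\cN(\tau)$.

We may assume $|a_\tau|\leq\frac12$, and we have $|s_\tau|\leq C\tau$. Hence $u\mapsto-a_\tau-s_\tau S_\tau(\omega,u)$ maps the closed unit ball to itself with Lipschitz constant at most $\frac12$. Let $u_\tau(\omega)$ be its fixed point. It is holomorphic in $\omega$. The contractions for $\tau$ and $2\tau$ differ by $\cN(\tau)$, and so do their fixed points.
\end{proof}

Put $H_\tau=g_\tau\circ\Pi_\tau$. Then $H_\tau-H_{2\tau}=\cN(\tau)$ on $\Omega_\tau$. Since $g(0)=0$, we may assume $|H_\tau|\leq1$.

\begin{lemma}\label{Continuation}
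We have $H_t(w)=\cN(t)$, uniformly for real $w$ with $|w|<r_\phi/2$ and $|w^\beta|\leq\kappa_\phi t/2$.
\end{lemma}

\begin{proof}
Let $\alpha=1/|\beta|$. There is an index $i$ with $\beta_i>0$ and $|w_i|\leq t^\alpha$. There are finitely many possible indices, so we may assume $i=1$. Write $w=(w_1,w')$ and $\delta=\kappa_\phi/(4|\beta|)$. For small $\tau$, the set $\Omega_\tau$ contains $\{|\omega_1|<\delta\tau\}\times T(\frac34r_\phi,\delta\tau)$.

\emph{Step 1: the limit of $H_\tau$ is flat along $w_1=0$.} This is a quasianalytic continuation in the spirit of \cite{BBB}. Since $g\in J\hR$, we have $g\in J+\fm^k$ for every $k$. Hence $|g_\tau(z)|\leq C_k(|f_\tau(z)|+|z|^k)+\cN(\tau)$ for $z=O(\tau^2)$. For $|\omega|\leq\tau^2$ we have $\Pi_\tau(\omega)=O(\tau^2)$, and therefore $H_\tau(\omega)=O(\tau^\infty)$. By Cauchy's estimates, every derivative of $H_\tau$ at $0$ tends to zero with $\tau$.

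For each $j$, Lemma \ref{Approximation}(a) applies to the family $D_{\omega_1}^jH_\tau(0,\omega')$. Its limit is of class $\cQ$ on the ball $|w'|<\frac34r_\phi$ and is flat at $0$. By quasianalyticity,
\begin{equation}\label{Flat}
\lim_{\tau\to0}D_{\omega_1}^jH_\tau(0,w')=0\qquad\text{for all $j\geq0$ and }|w'|<\tfrac34r_\phi .
\end{equation}

\emph{Step 2: smallness on a disc.} Let $\psi_\tau(\zeta)=H_\tau(\zeta,w')$ for $\tau\leq\tau_0$, with $\tau_0$ small and fixed. Put $e_{\tau_0}=\psi_{\tau_0}$ and $e_\rho=\psi_\rho-\psi_{2\rho}$ for $\rho<\tau_0$. There are $p$ and $C$, independent of $w'$, such that
\[
|e_\rho(\zeta)|\leq C\rho\,h_p(p\rho)\leq C\rho\,M_k^{[p]}(p\rho)^k\qquad\text{for $|\zeta|<\delta\rho$ and all }k.
\]
Let $P_k$ denote the operation of taking the Taylor polynomial of degree less than $k$ at $\zeta=0$. By \eqref{Flat}, $\sum_\rho P_ke_\rho=0$. Thus
\[
\psi_\tau=\sum_{\rho\geq\tau}(e_\rho-P_ke_\rho)-\sum_{\rho<\tau}P_ke_\rho .
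\]
For $|\zeta|\leq\delta\tau/2$, the $j$th Taylor term of $e_\rho$ is at most $2^{-j}(\tau/\rho)^j\sup|e_\rho|$. Every term that occurs above has $(\tau/\rho)^j\leq(\tau/\rho)^k$. Summing, we get $|\psi_\tau|\leq C'M_k^{[p]}(p\tau)^k$ with $C'$ independent of $k$. We minimize over $k$ and absorb $C'$ by increasing $p$. For small $\tau$ this gives
\[
|\psi_\tau(\zeta)|\leq h_p(p\tau)\qquad\text{for }|\zeta|\leq\delta\tau/2 .
\]

\emph{Step 3: from the disc to $w_1$.} Let $\tau\geq t$ be small. If $\zeta$ is within $\delta\tau$ of the segment from $0$ to $w_1$, then $|(\zeta,w')^\beta|\leq|w^\beta|+\beta_1\delta\tau<\kappa_\phi\tau$. So $\psi_\tau$ is holomorphic and bounded by $1$ there. Move the disc of radius $\delta\tau/2$ along the segment in steps of length at most $\delta\tau/4$. By the three circles theorem, each step raises the bound to a fixed power in $(0,1)$. At most $1+4t^\alpha/(\delta\tau)$ steps are needed, so
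\[
|H_\tau(w)|\leq h_p(p\tau)^{\exp(-C-Ct^\alpha/\tau)} .
\]
Moreover $H_t(w)-H_\tau(w)=\sum_{t\leq\rho<\tau}(H_\rho-H_{2\rho})(w)=\cN(\tau)$. After increasing $p$, the number $|H_t(w)|$ is at most twice the right hand side above. This holds for every small $\tau\geq t$, and Lemma \ref{Negligible}(b) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Small}]
Apply \eqref{Cover} to the balls $B_\phi=\{|w|<r_\phi/2\}$. Fix $\kappa_1>0$ so small that, in each of the finitely many charts obtained, $|s(w)|\leq\kappa_1t$ implies $|w^\beta|\leq\kappa_\phi t/2$.

By Lemma \ref{Maximum}, it suffices to consider $z=x+iy\in V_t$ with $|\Delta_t(z)|\geq t^{d-1}$, $|x|<r'$ and $|y|<\kappa't$, where $r'$ and $\kappa'$ are as small as we like. Put $s=\kappa_1t$ and $\xi=iy/s$. Lemma \ref{Approximation}(a) and Taylor's formula give
\[
f^*(x,s\xi)=f_t(z)+O(t^{2d+2})=O(t^{2d+2}),\qquad D_vf^*(x,s\xi)=Df_t(z)+O(t^{2d+1}).
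\]
The first $c\times c$ block of the last matrix has an inverse of size $O(t^{1-d})$. So \eqref{Model} holds with some $a=O(t)$ and $E=O(t)$. If $r'$, $\kappa'/\kappa_1$ and $t$ are small, then $(s,x,\xi,a,E)=\phi(w)$ for one of our charts and some $w\in B_\phi$. Lemma \ref{Continuation} gives $g_t(\Pi_t(w))=\cN(t)$.

It remains to compare $\Pi_t(w)$ with $z$. With $u=u_t(w)$ we have $\Pi_t(w)=z+s^{d+1}Eu+\cN(t)$. Since $f_t(z)=0$ and $f_t(\Pi_t(w))=\cN(t)$,
\[
\cN(t)=f_t(z+s^{d+1}Eu)=s^{2d+1}\big(u+O(t|u|)\big).
\]
Hence $u=\cN(t)$. So $\Pi_t(w)=z+\cN(t)$, and $g_t(z)=\cN(t)$.
\end{proof}

\section{From linear to nonlinear equations and the proof of Theorem \ref{Main}}\label{SecNonlinear}

In this section we assume Theorem \ref{Hull}. We use Popescu's theorem \cite{Popescu} in the following form: \emph{the completion of an excellent local ring $A$ is a filtered colimit of smooth $A$-algebras.} It concerns polynomial equations. To reduce \eqref{System} to this case, we look for the ideal of the graph of a solution in the ring of germs in $(x,y)$.

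\subsection{Proof of Theorem \ref{Main}}
The weight $M^*$ is given by Lemma \ref{Weights}. Let $A=\cQ_{n+m}$ and $\widehat A=\R[[x,y]]$. Put $\hat u=y-\hat y(x)$. Since $\hat y$ is a formal solution, $F=\hat a\hat u$ for an $l\times m$ matrix $\hat a$ over $\widehat A$. This defines a homomorphism
\[
A[a,u]/(F-au)\longrightarrow\widehat A,
\]
where the entries of $a$ and $u$ are indeterminates. By Popescu's theorem it factors through a smooth $A$-algebra $B$. After inverting an element of $B$ whose image in $\widehat A$ is a unit, we may assume that $B$ is standard smooth. That is,
\[
B=A[T_1,\dots,T_{k+m'}]/(P_1,\dots,P_k),\qquad \det(\partial P_i/\partial T_j)_{i,j\leq k}\ \text{ is invertible in }B .
\]
Let $\widehat T$ be the image of $T$ in $\widehat A^{k+m'}$. Write $\widehat T_{k+j}=\lambda_j+\hat\zeta_j$, where $\lambda_j(x,y)$ is affine and $\hat\zeta_j(x,y)$ has order at least $2$.

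By the implicit function theorem in $\cQ$, there is a germ $T(x,y,z)$ of class $\cQ$, with $z\in\R^{m'}$, such that
\[
T(0)=\widehat T(0),\qquad T_{k+j}=\lambda_j(x,y)+z_j,\qquad P_i(x,y,T(x,y,z))=0 .
\]
By uniqueness in the formal implicit function theorem, $\widehat T=T(x,y,\hat\zeta(x,y))$. The images of $a$ and $u$ in $B$ are polynomials in $T$. Substituting $T(x,y,z)$ into them, we obtain germs of class $\cQ$ with
\[
F(x,y)=a(x,y,z)\,u(x,y,z),\qquad u(x,y,\hat\zeta(x,y))=y-\hat y(x).
\]
The second identity shows that $u(0)=0$ and $D_yu(0)=I_m$. So the equation $u(x,y,z)=0$ defines a germ $y=Y(x,z)$, of class $C_{M^{[p]}}$ for some $p$. The first identity gives $F(x,Y(x,z))=0$. With $\hat z(x)=\hat\zeta(x,\hat y(x))$ we have $u(x,\hat y(x),\hat z(x))=0$, and formal uniqueness gives $\hat y(x)=Y(x,\hat z(x))$. For the last assertion, substitute a Taylor polynomial of $\hat z$ for $z$. \qed

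\subsection{Proof of Corollary \ref{Membership}}
The first statement is a special case of Theorem \ref{Main}. For the second, the Taylor series of $F$ is nonzero, so the germs $(D_y^jF)(x,Y(x,z))$ do not all vanish. Let $j\geq1$ be the first index for which this germ is nonzero. Differentiating $(D_y^{j-1}F)(x,Y)=0$ in $z$ gives $(D^j_yF)(x,Y)\,D_zY=0$. Since $\cQ_{n+m'}$ is a domain, $Y$ does not depend on $z$. Hence $\hat y$ is the Taylor series of $Y(x,0)$. \qed

\subsection{Proofs of Corollaries \ref{Smooth} and \ref{Equivalence}}
By Borel's lemma, $\hat z$ is the Taylor series of a smooth germ $z(x)$. Then $Y(x,z(x))$ is the solution required in Corollary \ref{Smooth}. For Corollary \ref{Equivalence}, apply Theorem \ref{Main} to $F(x,y)=f(y)-g(x)$. A solution with the same linear part as the formal change of coordinates is a diffeomorphism. \qed

\section{Finite generation of ideals}\label{SecFinite}

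We turn to Theorem \ref{Hull}. The main point is that $R$ is Noetherian. We argue by contradiction, in two steps. First we place a prime ideal that is not finitely generated over an admissible complete intersection. Then we construct a function which removes the superfluous components, so that Proposition \ref{Division} applies.

We use the following standard facts; see \cite[\S\S7, 8, 30]{Mat86} and \cite{Seidenberg}.
\begin{itemize}
\item If $I\subset\fm$ is an ideal and $R/I$ is Noetherian, then its completion $\hR/I\hR$ is faithfully flat over it.
\item For a prime $Q\subset\hR$, the gradients of the elements of $Q$ have rank $\hgt Q$ modulo $Q$. If $f_1,\dots,f_c\in Q$ have independent gradients modulo $Q$, then $\hR_Q/(f_1,\dots,f_c)$ is regular.
\item A derivation of $\hR$ that preserves an ideal preserves its minimal primes.
\end{itemize}

Suppose that $R$ is not Noetherian. Let $c$ be the largest value of $\hgt I\hR$ among the ideals $I$ that are not finitely generated. By Zorn's lemma, an ideal attaining this value lies in an ideal $P$ that is maximal among those not finitely generated. Then $\hgt P\hR=c$ and $R/P$ is Noetherian. By a theorem of Cohen \cite{Cohen}, $P$ is prime. By the choice of $c$,
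\begin{equation}\label{Induction}
R/I\ \text{ is Noetherian whenever }\ \hgt I\hR>c .
\end{equation}
We have $c\geq1$ because $P\neq0$. We also have $c<n$. Otherwise $\fm^k\subset P+\fm^{k+1}$ for some $k$, so $\fm^k\subset P$ by Nakayama's lemma, and $P$ would be finitely generated.

\begin{lemma}\label{Choice}
All the minimal primes of $P\hR$ have height $c$. After a real linear change of coordinates, there is an admissible pair $(f,\Delta)$ such that $J\subset P$, $\Delta\notin P$, and $J\hR$ is radical.
\end{lemma}

\begin{proof}
Let $Q$ be a minimal prime of $P\hR$. By flatness $Q\cap R=P$. Let $k$ be the rank modulo $P$ of the gradients of the elements of $P$. After renumbering the coordinates, choose $f_1,\dots,f_k\in P$ with $\delta=\partial(f_1,\dots,f_k)/\partial(x_1,\dots,x_k)\notin P$. The derivations
\[
X_jg=\frac{\partial(f_1,\dots,f_k,g)}{\partial(x_1,\dots,x_k,x_j)},\qquad j>k,
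\]
preserve $P$, hence $P\hR$, hence $Q$. They are independent modulo $Q$, since $(X_jx_i)_{i,j>k}=\delta I_{n-k}$. So the gradients of the elements of $Q$ have rank exactly $k$, and $\hgt Q=k$. This holds for every $Q$, so $k=c$.

Adding elements of $P^2$ to the $f_i$ does not change $\delta$ modulo $P$. We first use this to arrange that $\hgt(f_1,\dots,f_i)\hR=i$ for $i=1,\dots,c$ in turn. The minimal primes of $(f_1,\dots,f_{i-1})\hR$ have height less than $c$, so some $b_0\in P$ lies in none of them. Then $f_i+\lambda b_0^2$ lies in none of them for all but finitely many $\lambda\in\C$.

Next we make a Bertini argument (compare \cite{Flenner}). Choose a nonzero $b_0\in P$ outside those minimal primes of $(f_1,\dots,f_c)\hR$ that do not contain $P$. Put $b=b_0^2$ and $\varphi_i=f_i/b$. We choose $\lambda_1,\dots,\lambda_c\in\C$ successively, so that $\varphi_1,\dots,\varphi_i$ have independent gradients modulo every prime of $\hR[1/b]$ containing $\varphi_1-\lambda_1,\dots,\varphi_i-\lambda_i$.

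Suppose that $\lambda_1,\dots,\lambda_{i-1}$ have been chosen. Let $\mathfrak q$ be a minimal prime of the ideal generated by the $\varphi_j-\lambda_j$, $j<i$, and the $i\times i$ Jacobian minors of $\varphi_1,\dots,\varphi_i$. The domain $\hR/(\mathfrak q\cap\hR)$ is finite over a power series ring $\C[[v]]$. The derivations $\partial/\partial v_j$ extend to its fraction field. They map the domain into a finite module, so they are continuous and obey the chain rule in $x$. They kill $\varphi_1,\dots,\varphi_{i-1}$, and the gradient of $\varphi_i$ is a combination of the gradients of these. So they kill $\varphi_i$, and hence the coefficients of its minimal polynomial. Thus $\varphi_i$ is a complex constant modulo $\mathfrak q$. It suffices to take $\lambda_i$ different from these finitely many constants.

Replace $f_i$ by $f_i-\lambda_ib$, and let $Q$ be a minimal prime of the new ideal $J\hR$. Its height is at most $c$. If $b\notin Q$, the gradients of the new $f_i$ are independent modulo $Q$ by construction. If $b\in Q$, then $Q$ is a minimal prime of the old ideal and contains $b_0$. So it is a minimal prime of $P\hR$, and the gradients are independent because $\delta\notin Q$. Hence $J\hR$ is a generically reduced complete intersection of height $c$, and is therefore radical.

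After a generic real linear change of coordinates, the determinant in \eqref{Data} lies in no minimal prime of $J\hR$. Since $c<n$, the same holds for a generic linear form $\ell$. Then $(f,\Delta)$ is admissible. One of these minimal primes contains $P$, so $\Delta\notin P$.
\end{proof}

\begin{lemma}\label{Separation}
There is $u\in R\setminus P$ which belongs to every minimal prime of $J\hR$ that does not contain $P$.
\end{lemma}

\begin{proof}
\emph{Step 1: an approximate idempotent.} Let $\mathfrak b$ be the intersection of the minimal primes of $J\hR$ not containing $P$. We may assume that there is at least one. A prime containing $P\hR+\mathfrak b$ contains two distinct minimal primes of $J\hR$. The ring $\hR/J\hR$ is not regular at such a prime, so the prime contains $\Delta$. Thus
\begin{equation}\label{Power}
\Delta^m\in P\hR+\mathfrak b\qquad\text{for some }m\geq1 .
\end{equation}
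Let $g_1,\dots,g_l\in P$ generate $P\hR$. Since $J\hR$ is radical, $\mathfrak bP\subset J\hR$. So the linear congruences $(\Delta^m-\sum_jy_jg_j)\,g_i\equiv0$ modulo $J$ have a solution $y$ in $\hR$. The ring $R/(J,\Delta^{2m+1})$ is Noetherian by \eqref{Induction}, and by faithful flatness the congruences are solvable in it. We obtain $e\in(g_1,\dots,g_l)R$ with
\begin{equation}\label{Idempotent}
(\Delta^m-e)\,g_i\in J+\Delta^{2m+1}R\qquad\text{for all }i .
\end{equation}
In particular $e(\Delta^m-e)\in J+\Delta^{2m+1}R$.

It follows that there is a negligible $\eta_t>0$ such that $\theta_t=e_t/\Delta_t^m$ satisfies
\[
|\theta_t(1-\theta_t)|\leq C|\Delta_t|\leq\tfrac1{10}\qquad\text{on }V_t\cap\{|\Delta_t|>\eta_t\}.
\]
For the last inequality we used $\Delta(0)=0$ and decreased $r$. On this set $\theta_t$ is within $\frac15$ of $0$ or of $1$. Put $\varphi_t=1$ in the first case and $\varphi_t=0$ in the second. This function is locally constant. Lemma \ref{Extension}(b) gives $U\in\cA$ with $U_t=\Delta_t^{2c+5}\varphi_t+\cN(t)$ on $V_t$.

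\emph{Step 2: descent to $R$.} We claim that $(1-\sigma)U\in Z_c$. Let $\eps=\eps(t)$ be a negligible bound for $\eta_t$, $\eta_{2t}$, $|f_t-f_{2t}|$, $|\Delta_t-\Delta_{2t}|$ and $|e_t-e_{2t}|$. It suffices to consider $z\in V_t$ with $|\Delta_t(z)|\geq\eps^{1/(4m+4)}$, since $\Delta_t$ is negligible at the other points. Lemma \ref{Move} gives $z'\in V_{2t}$ with $|z'-z|\leq\eps^{1/2}$. Then $|\theta_{2t}(z')-\theta_t(z)|\leq C\eps^{1/4}$, so $\varphi_{2t}(z')=\varphi_t(z)$. Hence $U_t(z)-U_{2t}(z)=\cN(t)$, which proves the claim. By Lemma \ref{Descent}(a) there are $u\in R$ and $N$ such that
\begin{equation}\label{Values}
u_t=\Delta_t^N\varphi_t+\cN(t)\qquad\text{on }V_t .
\end{equation}

\emph{Step 3: the Taylor series of $u$.} Let $Q$ be a minimal prime of $J\hR$. Given an element of $\hR\setminus Q$, there is a formal arc $\gamma\in(\zeta\C[[\zeta]])^n$ along which $Q$ vanishes and the given element does not. Indeed, one chooses a prime of dimension one that contains $Q$ and avoids the element, and normalizes. We choose $\gamma$ with $\Delta\circ\gamma\neq0$, and also with $u\circ\gamma\neq0$ if $u\notin Q$.

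Let $\nu$ be the order of $\Delta\circ\gamma$, and let $k$ be large. Truncate $\gamma$ at order $k$ and evaluate it at $\zeta=t^2$. At the resulting point, $f_t=O(t^{2k})$ and $|\Delta_t|\asymp t^{2\nu}$. By Lemma \ref{Move} there is a point $z_t\in V_t$ at distance $O(t^{2k-2\nu})$ from it. For each $g\in R$, the value $g_t(z_t)$ is then given by the series $(g\circ\gamma)(t^2)$ up to $O(t^{2k-2\nu})$.

If $P\subset Q$, then $e\circ\gamma=0$. So $\theta_t(z_t)\to0$ and $\varphi_t(z_t)=1$ for small $t$. Since $k$ is arbitrary, \eqref{Values} gives $u\circ\gamma=(\Delta\circ\gamma)^N\neq0$. Such a $Q$ exists by Lemma \ref{Choice}, so $u\notin P$.

If $P\not\subset Q$, then $\mathfrak b\subset Q$. By \eqref{Power} and \eqref{Idempotent}, $(\Delta^m-e)\Delta^m\in Q+\Delta^{2m+1}\hR$. So $\theta_t(z_t)\to1$ and $\varphi_t(z_t)=0$ for small $t$. Now \eqref{Values} gives $u\circ\gamma=0$. By the choice of $\gamma$, this means $u\in Q$.
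\end{proof}

\subsection{Proof of Theorem \ref{Hull}}
The ideal $uP$ lies in every minimal prime of the radical ideal $J\hR$. So $uP\subset J\hR\cap R$. By Proposition \ref{Division}, the element $v=\Delta^Nu\notin P$ satisfies $vP\subset J$ for a suitable $N$. By the maximality of $P$, we have $P+vR=I+vR$ for a finitely generated ideal $I\subset P$. Since $P$ is prime, this gives $P=I+vP=I+J$. Thus $P$ is finitely generated, a contradiction.

So $R$ is Noetherian, and so is $\cQ_n$, because $R=\cQ_n\oplus i\cQ_n$. The completion of $\cQ_n$ is $\R[[x]]$, hence $\cQ_n$ is regular of dimension $n$. Finally we apply \cite[Theorem 102]{Mat80}: a regular local $\R$-algebra of dimension $n$ with residue field $\R$ is excellent if it has $\R$-derivations $D_1,\dots,D_n$ and elements $x_1,\dots,x_n$ with $D_ix_j=\delta_{ij}$. \qed

\section{Optimality of the loss of regularity}\label{SecOptimal}

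In this section we prove Theorem \ref{Optimal}. Theorem \ref{Main} shows that (iii) implies (i), and (i) clearly implies (ii). We assume (ii) and prove (iii). Divisors of this type were used by Thilliez \cite{Th01} to exhibit a loss in non-quasianalytic classes; for division in quasianalytic classes see also \cite{BK}. Flat functions are not available here, so we test against entire functions.

Fix $p$, and put $q=8p$ and $\varphi=x_1^q+ix_2$. Let $\mathcal B$ be the Banach space of smooth complex functions $g$ on $[-1,1]^2$ whose Taylor series at $0$ is divisible by $\varphi$, and for which
\[
\|g\|=\sup_{\alpha,x}\frac{|D^\alpha g(x)|}{(2e)^{|\alpha|}\alpha!M_{|\alpha|}}<\infty .
\]
Applying (ii) to the real and imaginary parts of $g\overline\varphi$, we see that $g/\varphi$ is of class $C_L$ near $0$ for each $g\in\mathcal B$. So $\mathcal B$ is the union over $A\in\mathbb N$ of the closed, convex, symmetric sets defined by
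\[
|D_{x_2}^k(g/\varphi)(x_1,0)|\leq A^{k+1}k!\,L_k\qquad\text{for all }k\geq0\text{ and }0<x_1\leq1/A .
\]
By Baire's theorem, there is $A$ such that these inequalities hold whenever $\|g\|\leq2$.

Let $k$ be large, and put
\[
t=1/\mu_k^{[p]},\qquad s=(4t)^{1/q},\qquad I=\#\{j:\mu_j<1/t\},\qquad I'=I+k .
\]
Then $h_p(t)=M_k^{[p]}t^k$ and $h(t)=M_It^I\geq t^{I'}$.

\emph{A bump function.} For $1\leq j\leq I$ let $a_j=\min\{1/(j\mu_j),\,s/(6pk)\}$ if $j\leq3pk$, and $a_j=1/(j\mu_j)$ otherwise. If $3pk<j\leq I$, then $\mu_j<\mu_k^{[p]}$, and \eqref{Mp} gives $\log(j/pk)\leq\mu_jt^{1/p}\leq1/t$. Therefore
\[
\sum_{j\leq I}a_j\leq\frac s2+t^{1/p}\sum_{3pk<j\leq I}\frac1{j\log(j/pk)}\leq\frac s2+t^{1/p}\log\frac1t\leq s .
\]
Let $\psi$ be the convolution of the indicator function of $[\frac52s,\frac{11}2s]$ with the uniform probability densities on $[-a_j/2,a_j/2]$, $1\leq j\leq I$. Then $0\leq\psi\leq1$, the support of $\psi$ lies in $[2s,6s]$, and $\psi=1$ on $[3s,5s]$. For $j\leq\min\{I,3pk\}$ we have $1/a_j\leq j\mu_j\cdot(6pk/j)\max\{1,1/(\mu_js)\}$. Since $\prod_j\max\{1,1/(\mu_js)\}=1/h(s)$,
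\[
\|\psi^{(j)}\|_{L^\infty}\leq\frac{2^j}{a_1\cdots a_j}\leq\frac{e^{6pk}}{h(s)}\,2^jj!\,M_j\qquad\text{for }0\leq j\leq I .
\]

\emph{Smoothing.} Define the entire function
\[
G=e^{-7pk}h(s)\ \psi*\gamma,\qquad \gamma(z)=\sqrt{I'/\pi}\ t^{-1}e^{-I'z^2/t^2}.
\]
On $\R$ we have $|G^{(j)}|\leq2^jj!M_j$ for $j\leq I$. On the strip $|\Imag z|\leq t$ we have $|G|\leq e^{I'}$ and $|G^{(I)}|\leq(2e)^II!M_I$. For $j>I$ we have $M_j\geq M_It^{I-j}$, so Cauchy's estimates give $|G^{(j)}|\leq(2e)^jj!M_j$ on $\R$. Moreover $G(4s)\geq\frac12e^{-7pk}h(s)$, and
\[
|G(z)|\leq e^{I'(1-s^2/t^2)}\qquad\text{for }|\Real z|\leq s,\ |\Imag z|\leq t .
\]

\emph{Exact divisibility.} Let $\Lambda=I't^{-1}\log(1/t)$ and
\[
g=G(x_1)\big(1-e^{-\Lambda\varphi}\big)=\varphi\,G(x_1)\int_0^\Lambda e^{-\lambda\varphi}\,d\lambda .
\]
On the polydiscs of radius $t$ centered in $[-1,1]^2$ we have $\Real\varphi\geq(\Real z_1)^q-2t$. So $|e^{-\Lambda\varphi}|\leq t^{2I'}$ where $|\Real z_1|\geq s$, and $|e^{-\Lambda\varphi}|\leq t^{-2I'}$ elsewhere. In both cases $|Ge^{-\Lambda\varphi}|\leq t^{I'}\leq h(t)$. By Cauchy's estimates, $|D^\alpha(Ge^{-\Lambda\varphi})|\leq\alpha!M_{|\alpha|}$ on $[-1,1]^2$. Hence $g\in\mathcal B$ and $\|g\|\leq2$.

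At the point $(4s,0)$ we have $\varphi=4^{q+1}t$. Keeping only the interval $k/t\leq\lambda\leq(k+1)/t$, which lies in $[0,\Lambda]$, we get
\begin{equation}\label{Lower}
A^{k+1}k!L_k\geq G(4s)\int_0^\Lambda\lambda^ke^{-4^{q+1}t\lambda}\,d\lambda\geq C^{-k-1}k!\,h(s)\,t^{-k},
\end{equation}
where $C$ depends only on $p$.

Finally let $j=K(t^{-1/q})$, which is large. Then $h(s)\geq h(t^{1/q})\geq t^{j/q}$. For $\lambda\geq t^{-1/8}$ we have $\mu_j\lambda^{-1/p}\leq1$, so $\lfloor K_p(\lambda)\rfloor\geq j/(6p)$. By \eqref{Integral}, $h_p(t)\leq t^{7j/(48p)}\leq t^{j/q}$. Thus $h(s)t^{-k}\geq h_p(t)t^{-k}=M_k^{[p]}$, and \eqref{Lower} gives (iii). \qed

\section{Proofs of the lemmas on weights and holomorphic approximations}\label{SecLemmas}

We now supply the proofs omitted in Section \ref{SecDivision}. We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hormander} in the following form. \emph{Let $\Omega$ be a pseudoconvex open subset of a fixed ball, let $\Phi$ be plurisubharmonic on $\Omega$, and let $\vartheta$ be a $\dbar$-closed $(0,1)$-form with $\int_\Omega|\vartheta|^2e^{-\Phi}<\infty$. Then $\dbar v=\vartheta$ has a solution with $\int_\Omega|v|^2e^{-\Phi}\leq C\int_\Omega|\vartheta|^2e^{-\Phi}$, where $C$ depends only on the ball.}

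\begin{proof}[Proof of Lemma \ref{Weights}]
Clearly $K_{p+1}\leq K_p\leq K$ and $K_{2p}\leq K_p/2$. By \eqref{Counting}, $M^{[p]}$ is a weight and the inequalities for $\mu_k^{[p]}$ hold. The choice $j=3pk$ in \eqref{Mp} gives
\[
\mu_k^{[p]}\leq\mu_{3pk}^p\leq\mu_{4pk-p+1}\cdots\mu_{4pk},
\]
so $M_k^{[p]}\leq M_{4pk}$. Writing $1/\mu_k=\int_{\mu_k}^\infty\lambda^{-2}d\lambda$, we see that \eqref{QA} is equivalent to $\int^\infty\lambda^{-2}\log K(\lambda)\,d\lambda=\infty$. For large $\lambda$, the choice $j=K(\lambda)$ gives
\[
\log K_p(\lambda)\geq\log K(\lambda)-\lambda^{1-1/p}-\log p .
\]
Since $\int^\infty\lambda^{-1-1/p}d\lambda<\infty$, the weight $M^{[p]}$ is quasianalytic.

We can therefore choose $1=k_1<k_2<\cdots$ so that $\sum_{k_p\leq k<k_{p+1}}1/(k\mu_k^{[p]})\geq1$ for each $p$. Put $\mu^*_k=\mu_k^{[p]}$ for $k_p\leq k<k_{p+1}$. These are the quotients of a quasianalytic weight $M^*$, and $\mu_k^*\geq\mu_k^{[p]}$ for all $k\geq k_p$.
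\end{proof}

\begin{proof}[Proof of Lemma \ref{Negligible}]
(a) The function $h_p(pt)$ is $O(t^\infty)$ and is nondecreasing in $p$ and $t$. By \eqref{Integral} and $K_{2p}\leq K_p/2$, we have $h_p\leq h_{2p}^2$. All the assertions follow from these facts.

(b) Put $\lambda=1/t$ and $\gamma=\alpha/(2p^2)$. Fix an integer $q\geq\max\{2/\gamma,\,18pe^{2C}/\alpha\}$. We show that $\eps(t)\leq h_q(qt)$ for small $t$. Let $j$ attain the maximum defining $K_q(\lambda/q)$. Then $\mu_j\leq\lambda/q$, and $j\to\infty$ as $t\to0$. By \eqref{Integral},
\begin{equation}\label{Target}
\log\frac1{h_q(qt)}\leq\frac jq\exp\big(-\mu_j\lambda^{-1/q}\big)\log\lambda .
\end{equation}

Suppose first that $\mu_j\leq\lambda^{\alpha/(2p)}$. Then $\lfloor K_p\rfloor\geq j/(6p)$ on $[\lambda^{\alpha/2},\infty)$. Take $\tau\in[t^\alpha,2t^\alpha)$. By \eqref{Integral},
\[
\log\frac1{\eps(t)}\geq e^{-2C}\frac j{6p}\log\frac{\lambda^{\alpha/2}}{2p}\geq e^{-2C}\frac{\alpha j}{18p}\log\lambda ,
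\]
which is at least the right hand side of \eqref{Target}.

Suppose now that $\mu_j>\lambda^{\alpha/(2p)}$. Take $\tau$ with $3p\mu_j\leq1/\tau<6p\mu_j$. Then $t\leq\tau\leq\tau_0$, and
\[
\log\frac1{h_p(p\tau)}\geq\lfloor K_p(\mu_j)\rfloor\geq\frac j{2p}\exp\big(-\mu_j^{1-1/p}\big).
\]
Both $\mu_j^{1-1/p}$ and $t^\alpha/\tau$ are $O(\mu_j\lambda^{-\gamma})$. So $\log(1/\eps(t))\geq(j/C')\exp(-C'\mu_j\lambda^{-\gamma})$ for a constant $C'$. This exceeds the right hand side of \eqref{Target} for large $\lambda$, because $1/q\leq\gamma/2$ and $\mu_j\lambda^{-1/q}\geq\lambda^{\gamma/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Approximation}]
(a) By Lemma \ref{Negligible}(a) we have $|U_\tau-U_{2\tau}|\leq\tau h_p(p\tau)$ for some $p$ and all small $\tau$. On $T(r',\kappa\tau/2)$, Cauchy's estimates give
\[
|D^\alpha(U_\tau-U_{2\tau})|\leq\alpha!\,(C/\tau)^{|\alpha|}\,\tau h_p(p\tau)\leq\tau\,(Cp)^{|\alpha|}\alpha!\,M^{[p]}_{|\alpha|}.
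\]
The last bound is summable over $\tau$, and the middle one is negligible for each $\alpha$. The assertions follow by writing $U_t=U_{t_0}+\sum_{t\leq\tau<t_0}(U_\tau-U_{2\tau})$.

(b) Suppose a holomorphic function is bounded by $1$ on a disc with real center, and by $\eps$ on its real diameter. By the two constants theorem it is bounded by $\eps^\theta$ on the concentric disc of half the radius, where $\theta>0$ is absolute. We apply this in each variable in turn, and use Lemma \ref{Negligible}(a).

(c) Let $g$ satisfy \eqref{DC} for the weight $M^{[p]}$, with constant $C$, on $|x|\leq r$. Put $k=\lfloor K_p(1/t)\rfloor$, and truncate the almost holomorphic extension at this order:
\[
\widetilde g_t(x+iy)=\sum_{|\alpha|<k}\frac{D^\alpha g(x)}{\alpha!}(iy)^\alpha,\qquad
\frac{\partial\widetilde g_t}{\partial\bar z_j}=\frac12\sum_{|\alpha|=k-1}\frac{D_{x_j}D^\alpha g(x)}{\alpha!}(iy)^\alpha .
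\]
We have $M_j^{[p]}t^j\leq1$ for $j\leq k$, and $M_k^{[p]}t^k=h_p(t)$. If $2nC\kappa\leq1$, then on $T(r,\kappa t)$ the function $\widetilde g_t$ is bounded by $2C$, and $\dbar\widetilde g_t=O(h_p(t)/t)=\cN(t)$. H\"ormander's theorem on this convex tube gives $v_t$ with $\dbar v_t=\dbar\widetilde g_t$ and $\|v_t\|_{L^2}=\cN(t)$. On a ball of radius $b$ centered at $z$, the Bochner--Martinelli formula gives
\[
|v_t(z)|\leq C_n\big(b^{-n}\|v_t\|_{L^2}+b\sup|\dbar v_t|\big).
\]
With $b=t^2$ we get $v_t=\cN(t)$ on a smaller tube. So $g_t=\widetilde g_t-v_t$ is a bounded family with $g_t=g+\cN(t)$ at the real points. By (b), $g_t-g_{2t}=\cN(t)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Move}]
The first and second derivatives of $\Psi_t$ are uniformly bounded, and $\|D\Psi_t(z)^{-1}\|\leq C/|\Delta_t(z)|$. So on the ball of radius $t^{3/2}|\Delta_t(z)|$ centered at $z$, the map
\[
z'\mapsto z'-D\Psi_t(z)^{-1}\big(\Psi_t(z')-\Psi_t(z)-b\big)
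\]
has Lipschitz constant $O(t^{3/2})$. It moves the center by at most $C|b|/|\Delta_t(z)|\leq Ct^2|\Delta_t(z)|$. The contraction principle gives $z'$ and the bound on $|z'-z|$. The bound on $\Delta_t(z')$ follows since $\Delta_t$ is uniformly Lipschitz. Holomorphic dependence follows from uniqueness and the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Extension}]
Let $\Omega$ be the part of a smaller tube where $|\Delta_t|>2\eta_t$. It is pseudoconvex. We first find $H_t$ holomorphic on $\Omega$ with
\begin{equation}\label{FirstExtension}
H_t=\Delta_t^{2k+2}\varphi_t\ \text{ on }V_t^k\cap\Omega,\qquad \|H_t\|_{L^2(\Omega)}\leq Ct^{-2k-2}.
\end{equation}
This is trivial for $k=0$. For $k\geq1$ write $f'=(f_{1,t},\dots,f_{k,t})$. Lemma \ref{Move} with $b=(-f'(z),0)$ gives a holomorphic map $\pi$ from $\Omega\cap\{|f'|<t^2|\Delta_t|^2\}$ to $V^k_t\cap\{|\Delta_t|>\eta_t\}$, which is the identity on $V_t^k\cap\Omega$. Fix a smooth function $0\leq\chi\leq1$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
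\[
\widetilde H=\Delta_t^{2k+2}\,\chi\Big(\frac{|f'|^2}{t^4|\Delta_t|^4}\Big)\,\varphi_t\circ\pi .
\]
On the support of $\dbar\widetilde H$ we have $|f'|\asymp t^2|\Delta_t|^2$, and the gradient of the cut-off factor is $O(t^{-2}|\Delta_t|^{-2})$. Hence $|\dbar\widetilde H|\,|f'|^{-k}\leq Ct^{-2k-2}$. Solve $\dbar v=\dbar\widetilde H$ on $\Omega$ with the weight $\Phi=2k\log|f'|$. Near each point of $V^k_t\cap\Omega$, the function $v$ is holomorphic and $|f'|^{-2k}$ is not integrable. So $v$ vanishes on $V_t^k\cap\Omega$, and $H_t=\widetilde H-v$ satisfies \eqref{FirstExtension}.

(a) A square integrable holomorphic function extends across the hypersurface $\Delta_t=0$. By the mean value inequality, the extensions of the $H_t$ form a moderate family.

(b) The function $\widetilde U=\big(1-\chi(|\Delta_t|^2/(25\eta_t^2))\big)\Delta_t^2H_t$ extends by zero to a smooth function on the tube, and $|\dbar\widetilde U|\leq C\eta_t|H_t|$. So there is a holomorphic $U'_t$ with $\|U_t'-\widetilde U\|_{L^2}\leq C\eta_tt^{-2k-2}$. The family $U'$ is moderate. If $|\Delta_t(z)|\geq\eta_t^{1/(4n)}$, then $U'_t-\widetilde U$ is holomorphic on the ball of radius $\eta_t^{1/(2n)}$ centered at $z$. The mean value inequality gives
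\[
|U_t'(z)-\Delta_t(z)^2H_t(z)|\leq C\eta_t^{1/2}t^{-2k-2}=\cN(t).
\]
At the other points $\Delta_t=\cN(t)$. Hence $U=\Delta U'$ has the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{OneScale}]
(a) We use induction on $k$, starting from $\Delta Z_0=0$. Let $W\in Z_k$, and let $\eps_t>0$ be a negligible bound for $|\Delta_tW_t|$ on $V^k_t$. Apply Lemma \ref{Extension}(a) to $\Delta_tW_t/\eps_t$. We get a moderate $U$ such that $W'_t=\Delta_t^{2k+3}W_t-\eps_tU_t$ vanishes on $V_t^k\cap\{\Delta_t\neq0\}$. Note that $W'=\Delta^{2k+3}W$ in $\cA$.

The function $\Delta_t^2W'_t/f_{k,t}$ is holomorphic on the manifold $V_t^{k-1}\cap\{\Delta_t\neq0\}$, on which $f_{k,t}$ has no critical points. It is bounded by a power of $1/t$. This is clear where $|f_{k,t}|\geq t^2|\Delta_t|^2$. Any other point is within $C|f_{k,t}|/|\Delta_t|$ of a zero of $W'_t$ by Lemma \ref{Move}, and the derivatives of $W'$ are moderate. Applying Lemma \ref{Extension}(a) on $V_t^{k-1}$, we find $U'\in\cA$ with $\Delta^{2k+2}W'-f_kU'\in Z_{k-1}$. The induction hypothesis finishes the proof, with an exponent that depends only on $c$.

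(b) Let $\eps=\eps(t)>0$ be a negligible bound for $|\Delta_tf_{k,t}W_t|$ on $V_t^{k-1}$. It suffices to consider $z\in V_t^{k-1}$ with $|\Delta_t(z)|\geq\eps^{1/8}$. Apply Lemma \ref{Move} with $b$ equal to $\pm\eps^{1/2}$ times the $k$th basis vector. For one of the two signs, the point $z'\in V_t^{k-1}$ satisfies $|f_{k,t}(z')|\geq\eps^{1/2}$, and therefore $|\Delta_tW_t|(z')\leq\eps^{1/2}$. Since $|z'-z|\leq C\eps^{3/8}$ and $W$ is moderate, $\Delta_t(z)W_t(z)=\cN(t)$.
\end{proof}

\end{document}
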